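\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\CC}{\mathcal C}
\newcommand{\BB}{\mathcal B}
\newcommand{\dd}{\mathbf d}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\def\eps{\epsilon}

\begin{document}

\title{A converse to Mitchell's theorem on metric tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact geodesic space whose blow-ups converge at a polynomial rate is itself a Carnot-Carath\'eodory space. It is a smooth manifold, and its distance comes from a H\"older continuous distribution with a H\"older continuous norm. Such a space is Ahlfors regular and supports a $1$-Poincar\'e inequality. Nothing is assumed about the shape of the tangents, which may change from point to point. As an application we characterize, among metric spaces, the contact manifolds with a H\"older sub-Finsler metric.
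\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to recover a sub-Riemannian structure on a metric space from the speed at which its blow-ups converge.
By Mitchell's theorem \cite{Mitchell}, an equiregular sub-Riemannian manifold has a unique tangent at each point, and this tangent is a Carnot group. The blow-ups approach it at a polynomial rate; see \cite{Bellaiche, KV}, and \cite{LNT} for recent work on the exponent.
In the opposite direction, Le Donne \cite{LD11} proved that a geodesic space with a doubling measure and with unique tangents almost everywhere has Carnot groups as tangents almost everywhere.

That theorem identifies the tangents but does not describe the space. Two difficulties are pointed out in \cite{LD11b}. First, information at almost every point does not even produce manifold points \cite{HH}. Second, a Carnot tangent is not a local model. Its isomorphism class can vary with the point, and a sub-Riemannian Lie group can fail to be locally biLipschitz equivalent to its tangent \cite{LOW}. So one cannot hope to parametrize the space by its tangent in a biLipschitz way. We shall instead construct the horizontal distribution on the space itself.

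Let $\dd$ be the pointed Gromov-Hausdorff distance, recalled in Section 2, and write $r^{-1}X$ for $(X,d/r)$. Let $\omega$ be a nondecreasing function with $\omega(0^+)=0$. We say that a proper metric space $X$ has {\em tangents with rate $\omega$} on a set $\Omega\subseteq X$ if there are $r_0>0$ and pointed proper spaces $T_x$ such that
\begin{equation}\label{rate}
\dd\big((r^{-1}X,x),T_x\big)\leq\omega(r),\qquad x\in\Omega,\quad 0<r<r_0.
\end{equation}
If $\Omega$ is not mentioned, then $\Omega=X$. The rate is {\em polynomial} if $\omega(r)=Cr^\alpha$ for some $C,\alpha>0$. The condition involves no measure, no group, and no model space.

\begin{theorem}\label{main}
Let $X$ be a compact geodesic space that has tangents with a polynomial rate. Then $X$ is isometric to $(M,d_{CC})$, where $M$ is a closed smooth manifold and $d_{CC}$ is the distance of a H\"older sub-Finsler structure $(\Delta,\norm{\cdot})$ on $M$. Each $T_x$ is a Carnot group of the same dimension as $M$, and its first layer is isometric to $(\Delta_x,\norm{\cdot})$.
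\end{theorem}

Here a {\em continuous sub-Finsler structure} is a continuous sub-bundle $\Delta\subseteq TM$ with a continuous norm. It is {\em H\"older} if, in local coordinates, the unit ball of $\Delta_x$ is a H\"older function of $x$ for the Hausdorff distance. Its Carnot-Carath\'eodory distance is
$$d_{CC}(x,y):=\inf\Big\{\int_0^1\norm{\dot\gamma}\;:\;\gamma\text{ Lipschitz from $x$ to $y$},\ \dot\gamma\in\Delta\text{ a.e.}\Big\}.$$
A {\em Carnot group} is a simply connected Lie group whose Lie algebra has a grading $\g=V_1\oplus\dots\oplus V_s$ and is generated by the first layer $V_1$. It always carries the left-invariant distance $d_{CC}$ given by some norm on $V_1$. Its Hausdorff dimension is $Q=\sum j\dim V_j$.

In general the distribution in Theorem \ref{main} cannot be taken smooth, even locally; see Example \ref{ex-rough}. For Heisenberg tangents it can, and we obtain a complete metric characterization.

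\begin{theorem}\label{contact}
Let $X$ be a compact geodesic space.
\begin{enumerate}
\item $X$ is isometric to a smooth manifold with a H\"older Finsler metric if and only if it has tangents with a polynomial rate and these are normed vector spaces.
\item $X$ is isometric to a smooth contact manifold, with the distance given by a H\"older norm on the contact distribution, if and only if it has tangents with a polynomial rate and these are Heisenberg groups.
\end{enumerate}
\end{theorem}

The closest earlier results concern Euclidean tangents. Cheeger and Colding \cite{CC} and David and Toro \cite{DT} parametrized metric spaces that are close to $\R^n$ at all scales. Under summability conditions the parametrization is biLipschitz; see \cite{Toro, GV}. Fefferman, Ivanov, Kurylev, Lassas, and Narayanan \cite{FIKLN} characterized manifolds of bounded curvature and injectivity radius by the property that their $r$-balls are $Kr^3$-close to Euclidean ones. In sub-Riemannian geometry, the search for an intrinsic description goes back to Gromov \cite{Gromov96}. The axiomatic approach of Buliga \cite{Buliga} starts from a given field of dilations on the space.

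From \cite{CC} we borrow the plan of building one manifold for each scale and comparing consecutive ones. Each of these manifolds is obtained by embedding and averaging projections, in the spirit of \cite{FMN, FIKLN}. Two further points make the plan work here. An approximate isometry between two possibly different Carnot groups is polynomially close to a smooth map. Moreover, the first layer is the direction that dilations contract the least, and this makes the approximate horizontal planes converge.

\subsection{Further consequences}

Theorem \ref{main} follows from a local statement, in which a power of the logarithm is a sufficient rate. The statement also provides the basic tools of first-order analysis. We write $\Lip f$ for the pointwise upper Lipschitz constant of $f$.

\begin{theorem}\label{local}
For every $n$ there is $p=p(n)$ with the following property. Let $X$ be a proper geodesic space and let $\Omega\subseteq X$ be open and connected. Assume that on $\Omega$ the space has tangents, of topological dimension at most $n$, with rate $\omega(r)=O(|\log r|^{-p})$. Let $W$ be an open set with compact closure in $\Omega$. Then $W$ has a smooth structure and a continuous sub-Finsler structure $(\Delta,\norm{\cdot})$ such that the following hold.
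\begin{enumerate}
\item Each $T_x$, $x\in W$, is a Carnot group of the same dimension as $W$, with first layer isometric to $(\Delta_x,\norm{\cdot})$. Its Hausdorff dimension $Q$ does not depend on $x$.
\item A curve in $W$ is $1$-Lipschitz for $d$ if and only if it is Lipschitz in coordinates, with $\dot\gamma\in\Delta$ and $\norm{\dot\gamma}\leq1$ almost everywhere. Hence $d=d_{CC}$ near each point, and everywhere if $W=X$.
\item If the rate is polynomial, the sub-Finsler structure is H\"older.
\item There is a measure $\mu$ on $W$, with positive continuous density, such that $\mu(B(x,r))/r^Q\to1$ locally uniformly as $r\to0$.
\item For each compact $E\subseteq W$ there is $C$ such that, for $x\in E$, $r<1/C$, and every $d$-Lipschitz function $f$,
$$\inf_{c\in\R}\int_{B(x,r)}|f-c|\,d\mu\leq Cr\int_{B(x,Cr)\cap W}\Lip f\,d\mu.$$
\end{enumerate}
\end{theorem}

By (4) and (5), Cheeger's differentiation theorem \cite{Cheeger} applies to these spaces. Poincar\'e inequalities for other non-smooth distributions, given by explicit vector fields, were recently proved in \cite{EL}. Some logarithmic rate is needed in Theorem \ref{local}: Example \ref{ex-slow} shows that it is false with $p=1/3$.

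If the rate is only assumed point by point, the conclusion survives on a large set.

\begin{corollary}\label{pointwise}
Let $X$ be a proper geodesic space. Assume that for each $x\in X$ there are a pointed proper space $T_x$ and $\alpha_x>0$ with $\dd((r^{-1}X,x),T_x)=O(r^{\alpha_x})$ as $r\to0$. Then an open dense subset of $X$ is locally isometric to smooth manifolds with H\"older sub-Finsler structures.
\end{corollary}

For general tangents we do not obtain an equivalence as in Theorem \ref{contact}, and we make no attempt to optimize $p(n)$.

\begin{question}
Which condition on the vector fields of a H\"older sub-Finsler structure is equivalent to having tangents with a polynomial rate?
\end{question}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Pointed spaces and families of Carnot groups}

Following \cite{Gromov81}, $\dd((X,x),(Y,y))$ is the infimum of $1/2$ and of the numbers $\eps$ with this property: the two distances extend to $X\sqcup Y$ so that $d(x,y)<\eps$ and each of the balls $B_X(x,1/\eps)$, $B_Y(y,1/\eps)$ lies in the $\eps$-neighborhood of the other space. This is a distance on isometry classes of pointed proper spaces, and it induces pointed Gromov-Hausdorff convergence.

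An {\em $\eps$-isometry} is a Borel map $f$, defined on a ball $B(a,R)$, that changes distances by at most $\eps$ and whose image comes within $\eps$ of each point of $B(f(a),R-\eps)$. We denote by $f^-$ a coarse inverse. Coarse inverses, compositions, and restrictions to smaller balls are $C\eps$-isometries. If \eqref{rate} holds and $r$ is small, there is a base point preserving $5\omega(r)$-isometry from the ball of radius $100$ in $T_x$ to $r^{-1}X$.

The {\em type} of a Carnot group is the sequence $(\dim V_1,\dots,\dim V_s)$. Fix a type, with $m=\dim V_1$ and total dimension $n$. Fix a scalar product with orthogonal layers on the free nilpotent Lie algebra of step $s$ over $\R^m$. A Carnot group of this type is described by a graded ideal $I$ and a norm on $\R^m$. By John's theorem we may assume $\norm{v}\leq|v|\leq\sqrt m\norm{v}$. A graded orthonormal basis of $I^\perp$ identifies the Lie algebra, and through the exponential map the group, with $\R^n$.

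These data form a compact set $\CC$. The group law is polynomial, with coefficients that are continuous on $\CC$. The distance $d(0,u)$ is the minimum over $u+I$ of the distance from the identity in the free group, so it is jointly continuous in $u$ and in the data. Using the dilations $\delta_t$, which multiply $V_j$ by $t^j$, we get uniformly on $\CC$
\begin{equation}\label{ballbox}
d(0,u)\asymp\sum_j|u_j|^{1/j},\qquad C^{-1}|u-v|\leq d(u,v)\leq C|u-v|^{1/s},
\end{equation}
where the second estimate holds on bounded sets. We write $\BB\subset V_1$ for the closed unit ball of the norm. Haar measure is normalized so that balls of radius $r$ have measure $r^Q$.

Let $|\nabla_GF|$ be the norm of the horizontal differential of a smooth function on $G\in\CC$. Integrating along a geodesic from $0$ to $g$ bounds the $L^1$ norm of $F(\,\cdot\,g)-F$ by $d(0,g)$ times that of $|\nabla_GF|$. As in \cite{Varopoulos}, averaging over $g$ gives
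\begin{equation}\label{PIG}
\int_{B(a,r)}|F-F_{B(a,r)}|\leq Cr\int_{B(a,3r)}|\nabla_GF|,
\end{equation}
with $C$ depending only on $Q$. For left translations by small $g$ we have
\begin{equation}\label{left}
\int_{B(0,1/10)}|F(gu)-F(u)|\,du\leq C|g|^{1/s}\int_{B(0,1)}|\nabla_GF|.
\end{equation}
Indeed, let $t=C|g|^{1/s}$ bound $d(gu,u)$, and let $F_t(u)$ be the mean of $F$ on $B(u,t)$. The estimate for right translations controls $F-F_t$, and \eqref{PIG} on $B(u,2t)$ controls $F_t(gu)-F_t(u)$.

\begin{lemma}\label{carnot}
Let $X$ be proper and geodesic, and let \eqref{rate} hold on an open set $\Omega$. Then $T_x$ is a Carnot group that depends continuously on $x\in\Omega$, and its type is locally constant.
\end{lemma}

\begin{proof}
The map $x\mapsto T_x$ is a uniform limit of continuous maps. If $y\in T_x$ is the limit of points $x_i\in r_i^{-1}X$, then
$$(T_x,y)=\lim\,(r_i^{-1}X,x_i)=\lim T_{x_i}=T_x$$
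as pointed spaces. So the isometry group of $T_x$ is transitive. Moreover, $T_x$ is proper, geodesic, and isometric to all its rescalings. By \cite{LD15}, every space with these four properties is a Carnot group.

By continuity, the number of unit balls needed to cover a ball of radius $2$ in $T_x$ is locally bounded. Hence so is $Q$, and locally only finitely many types occur. Isometric Carnot groups are isomorphic \cite{Pansu}, so different types give disjoint compact sets of pointed spaces.
\end{proof}

\section{Proofs}

We leave aside the trivial case of a one-point space, and we fix a type. A map between open subsets of groups in $\CC$ or of Euclidean spaces is {\em tame} if it is smooth and its derivatives up to order $20$ are bounded in terms of the type only. Some of the operations below lose a derivative, and we keep the word for the resulting maps. Fewer than ten derivatives are lost in total.

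Given a small parameter $\eps$, we write $u\approx v$ if $u$ and $v$ are at distance at most $C\eps^\beta$. The exponent $\beta>0$ may change finitely many times and depends only on the type. By \eqref{ballbox}, in a group it does not matter which of the two distances is used. By the Landau-Kolmogorov inequality, if two tame maps satisfy $f\approx g$, then so do their lower-order derivatives on a slightly smaller set. We use this without further comment. All radii are fixed numbers, all balls in groups lie in $B(0,100)$, and $\eps$ is as small as the constants require.

The first proposition is the source of all the smoothness in the paper.

\begin{proposition}\label{smoothing}
Let $G,G'\in\CC$ and $R<R'$. For every $\eps$-isometry $f:B_G(a,R')\to G'$ there is a tame map $\tau:B_G(a,R)\to G'$ with $\tau\approx f$.
\end{proposition}

The differential of a map between groups is regarded, through left translations, as a linear map $A:\g\to\g'$. We call $A$ {\em $\eta$-admissible} if
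\begin{equation}\label{admissible}
|A|,\,|A^{-1}|\leq C_0,\qquad d_H(A\BB,\BB')\leq\eta,\qquad\big||\det A|-1\big|\leq\eta.
\end{equation}
Here $d_H$ is the Euclidean Hausdorff distance, the determinant refers to the normalized Haar measures, and $C_0\geq1$ depends only on the type.

\begin{lemma}\label{differential}
Let $f$ be as above, and let $\tau\approx f$ be tame on $B(a,R')$. Then the image of $\tau$ contains $B(f(a),R)$. On $B(a,R)$, the map $\tau$ is $C_0$-biLipschitz for the Euclidean distance, and its differentials are $\eta$-admissible with $\eta\approx0$.
\end{lemma}

From these two facts we shall get a smooth structure in which the Gromov-Hausdorff approximations at all scales can be replaced by charts. We write $G_x\in\CC$ for a representative of $T_x$, and $\BB_x$ for its horizontal unit ball.

\begin{proposition}\label{charts}
Let $X,\Omega,W$ be as in Theorem \ref{local}. Set $\theta=1/(10C_0)$ and $r_k=\theta^k$. There are a smooth submanifold $M$ of some $\R^N$, a homeomorphic identification of $W$ with an open subset of $M$, and smooth open embeddings
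$$\sigma_{k,x}:B_{G_x}(0,3)\to M,\qquad x\in W,\quad k\geq k_0,$$
with the following properties, where $\eta_k=C\omega(r_k)^\beta$.
\begin{enumerate}
\item[(a)] The image of $\sigma_{k,x}$ contains $W\cap B(x,2r_k)$, and it lies in $W$ if $B(x,5r_k)\subseteq W$. If $y=\sigma_{k,x}(u)$ and $y'=\sigma_{k,x}(u')$ belong to $W$, then
$$|d(y,y')/r_k-d(u,u')|\leq\eta_k,\qquad|d(x,y)/r_k-d(0,u)|\leq\eta_k.$$
\item[(b)] The differentials of $\sigma_{k,y}^{-1}\circ\sigma_{k,x}$ are $\eta_k$-admissible.
\item[(c)] $\sigma_{k+1,x}=\sigma_{k,x}\circ\delta_\theta\circ\tau_{k,x}$, where $\tau_{k,x}$ is tame and $C_0$-biLipschitz, and its differentials are $\eta_k$-admissible.
\item[(d)] The maps $\sigma_{k_0,x}$ are tame and uniformly biLipschitz into $\R^N$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{smoothing}}
Put $\rho=(R'-R)/3$ and $k_t(r)=c\,t^{-Q}(1-r/t)_+$. Choose $c$ so that $k_t(d(0,\cdot))$ has integral $1$. The same $c$ works in both groups.

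\smallskip\noindent{\bf Step 1.} {\em If $u$ is supported in $B(f(a),R+2\rho)$, and $u$ and its Lipschitz constant are bounded by $C$, then $\int u\circ f=\int u+O(\sqrt\eps)$.}

We use the double integral from Christensen's uniqueness theorem \cite{Christensen}:
$$\int_{B(a,R')}\int_{G'}k_t\big(d(f(x),y)\big)\,u(y)\,dy\,dx.$$
Integrating first in $y$ gives $\int u\circ f+O(t)$. Next, for $y$ in the support of $u$, choose $x_y$ with $d(f(x_y),y)\leq\eps$. Then $|d(f(x),y)-d(x,x_y)|\leq2\eps$, so the integral of the kernel in $x$ is $1+O(\eps/t)$. Take $t=\sqrt\eps$.

\smallskip\noindent{\bf Step 2.} Fix an integer $L>20s$, and let $\kappa(z)=k_{\rho/L}(d(0,z))$. Consider the operator
$$Su(x)=\int k_{\rho/L}\big(d(x,y)\big)u(y)\,dy=(u*\kappa)(x)$$
on $G$, and the analogous operator $S'$ on $G'$. Step 1 gives $S(u\circ f)=(S'u)\circ f+O(\sqrt\eps)$ on $B(a,R+\rho)$, for every polynomial $u$ of bounded degree and with bounded coefficients.

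Give weight $j$ to the coordinates of $V_j$. If $u$ is a polynomial, then $x\mapsto u(xz)-u(x)$ has smaller weighted degree than $u$. So $S'$ is unipotent on the polynomials of weighted degree at most $s$, and its inverse there is bounded uniformly on $\CC$. Hence the identity map of $G'=\R^n$ equals $(S')^Lq$, where $q$ is a polynomial map with bounded coefficients. Extend $q\circ f$ by zero and set $\tau=S^L(q\circ f)$. Applying the commutation estimate $L$ times, we get $\tau=f+O(\sqrt\eps)$ on $B(a,R)$.

\smallskip\noindent{\bf Step 3.} {\em The $L$-fold convolution of $\kappa$ is bounded in $C^{20}$.}

By \eqref{ballbox}, $\kappa$ is $1/s$-H\"older for the Euclidean distance. Taking differences of Euclidean mollifications, write $\kappa=\sum_{j\geq0}\kappa_j$, with uniformly bounded supports and $\norm{\kappa_j}_{C^l}\leq C2^{j(l-1/s)}$ for $l\leq 20$. A convolution $\kappa_{j_1}*\dots*\kappa_{j_L}$ is a superposition of bounded two-sided translates of any one of its factors. So we can let all derivatives fall on the factor with the smallest index:
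$$\norm{\kappa_{j_1}*\dots*\kappa_{j_L}}_{C^{20}}\leq C\,2^{20\min j_i-\frac1s\sum j_i}\leq C\,2^{-(\frac1s-\frac{20}L)\sum j_i}.$$
This is summable. Therefore $\tau$ is bounded in $C^{20}$, and a slight mollification makes it smooth. \qed

\proof[Proof of Lemma \ref{differential}]
Proposition \ref{smoothing} gives a tame $\tau'\approx f^-$. On slightly smaller balls, $\tau'\circ\tau$ and $\tau\circ\tau'$ are tame and uniformly close to the identity, hence $C^1$-close to it. This gives the claim on the image, the biLipschitz bound, and the bounds on $A$ and $A^{-1}$.

Let $\eta\approx0$ bound the distortion of $\tau$, and put $t=\sqrt\eta$. For $v\in\BB$, the element $g=\tau(u)^{-1}\tau(u\cdot tv)$ satisfies $g=tAv+O(t^2)$ and $d(0,g)\leq t+t^2$. Its first-layer component has norm at most $t+t^2$. By \eqref{ballbox}, its other components are $O(t^2)$. So $Av$ is within $Ct$ of $\BB'$. The same argument applies to $\tau^{-1}$, and thus $d_H(A\BB,\BB')\approx0$.

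Finally, let $j$ be the absolute Jacobian of $\tau^{-1}$, which is a uniformly Lipschitz function. Step 1 gives $\int u\,(j-1)\approx0$ for test functions $u$. Taking for $u$ a cutoff function times $j-1$, we see that $j\approx1$ in $L^2$, and hence uniformly. \qed

\subsection{Proof of Proposition \ref{charts}}
By Lemma \ref{carnot}, all the groups $G_x$, $x\in\Omega$, have the same type.

\smallskip\noindent{\bf Step 1: one manifold for each scale.}
Fix a large $k$, rescale $X$ so that $r_k=1$, and let $\eps=5\omega(r_k)$. Let $W^+\subseteq\Omega$ be the $20$-neighborhood of $W$. For $x\in W^+$, fix an $\eps$-isometry $\phi_x:B_{G_x}(0,100)\to X$ with $\phi_x(0)=x$.

Let $\{x_a\}$ be a maximal $1$-separated subset of $W^+$; it is finite. Let $b_a:G_{x_a}\to[0,1]$ be tame, equal to $1$ on $B(0,25)$, and supported in $B(0,26)$. Define a map into a Euclidean space by
$$\Phi(y)=\Big(b_a(\phi_{x_a}^-y)\,\big(1,\phi_{x_a}^-y\big)\Big)_a,$$
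where the $a$-th entry is zero outside $B(x_a,99)$. No estimate below depends on the dimension of the target.

Let $x\in W^+$. On $B(x,21)$ only the entries with $d(x,x_a)<50$ matter, and their number is bounded. Applying Proposition \ref{smoothing} to the maps $\phi_{x_a}^-\circ\phi_x$, we get a tame map $\psi_x\approx\Phi\circ\phi_x$ on $B(0,20)$. An entry with $d(x,x_a)\leq1$ has the form $(1,\tau)$, so $\psi_x$ is a uniformly biLipschitz embedding by Lemma \ref{differential}. Looking at the same entry of $\Phi$, we also get
\begin{equation}\label{separation}
d(x,y)\leq C|\Phi(x)-\Phi(y)|^{1/s}+C\eps\qquad\text{if }|\Phi(x)-\Phi(y)|<1/2.
\end{equation}

Fix a small constant $c>0$ with two properties. First, the nearest point projection $N_x$ onto the image of $\psi_x$ is tame on the $10c$-neighborhood of $\psi_x(B(0,15))$, and the nonzero eigenvalues of $DN_x$ exceed $3/4$ there. Second, \eqref{separation} gives $d(x,y)<1$ when $|\Phi(x)-\Phi(y)|<30c$.

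Choose points $y_i\in W^+$ whose images form a maximal $c$-separated subset of $\Phi(W^+)$. The balls $B(\Phi(y_i),3c)$ have bounded overlap. Let $\chi_i$ be a tame partition of unity subordinate to them on the $c$-neighborhood of $\Phi(W^+)$, and set
$$\Psi=\sum_i\chi_iN_{y_i}.$$

For $x\in W$, consider the tube of points $z=\psi_x(u)+w$, where $u\in B(0,10)$, the vector $w$ is normal to the image of $\psi_x$ at $\psi_x(u)$, and $|w|<c/2$. Suppose that the support of $\chi_i$ meets a slight enlargement of this tube. Then $y_i\in B(x,12)$, and on $B(0,2)$ we have $\psi_{y_i}\approx\psi_x\circ\tau$ for a tame $\tau\approx\phi_x^-\circ\phi_{y_i}$. By \eqref{separation}, no other part of either surface enters $B(\Phi(y_i),20c)$. Hence $N_{y_i}\approx N_x$ on the support of $\chi_i$. It follows that $\Psi\approx N_x$ on the tube, together with derivatives.

On the union of the tubes, let $\Pi(z)$ be the spectral projection of the symmetric part of $D\Psi(z)$ for the eigenvalues below $1/2$. Define
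$$Z=\{z\;:\;\Pi(z)(z-\Psi(z))=0\}.$$
The operator $DN_x(z)$ is symmetric, and its kernel is the normal space at $N_x(z)$. So in the tube of $x$ the map $\Pi(z)$ is $\approx$ to the projection $\Pi_x(z)$ onto that normal space. In particular $\Pi_x(z)$ is injective on the range of $\Pi(z)$, and the equation of $Z$ is equivalent to $\Pi_x\Pi(z-\Psi)=0$. In the coordinates $(u,w)$ this reads $w+e(u,w)=0$, where $e\approx0$ is tame and normal. By the contraction principle and the implicit function theorem, there is a unique solution $w(u)$, and it is tame and $\approx0$.

Thus $Z$ is a smooth submanifold, and its intersection with the tube of $x$ is parametrized by a tame, uniformly biLipschitz map
$$\sigma_x=\psi_x+w\approx\Phi\circ\phi_x\qquad\text{on }B(0,10).$$
Its inverse is the restriction of the tame map $\psi_x^{-1}\circ N_x$. For $x,y\in W$ we obtain
\begin{align}
\sigma_x(u)=\sigma_y(u')\quad&\Longrightarrow\quad\phi_x(u)\approx\phi_y(u'),\label{same}\\
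\phi_x(u)\in B(y,9)\quad&\Longrightarrow\quad\sigma_x(u)=\sigma_y(u')\text{ for some }u'\approx\phi_y^-\phi_x(u).\label{transition}
\end{align}
The first implication follows from \eqref{separation}. The second holds because $\sigma_x(u)$ is then a point of $Z$ in the tube of $y$. Set
$$M_k=\bigcup_{x\in W}\sigma_x(B(0,3)),\qquad\sigma_{k,x}=\sigma_x,\qquad\phi_{k,x}=\phi_x.$$
Property (b) follows from \eqref{same}, \eqref{transition}, and Lemma \ref{differential}.

\smallskip\noindent{\bf Step 2: consecutive scales.}
Let primes denote the objects of level $k+1$. From now on the constant in $\approx$ may depend on $\theta$, but the bounds for tame maps do not. This is what allows us to choose $\theta$ in terms of $C_0$.

The map $\delta_{1/\theta}\circ\phi_x^-\circ\phi'_x$ is a $C\eps/\theta$-isometry, so on $B(0,10)$ it is $\approx$ to a tame map $\tau_x$. Put
$$P_x=\sigma_x\circ\delta_\theta\circ\tau_x\circ(\sigma'_x)^{-1}.$$
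Then $P_x\circ\sigma'_x\approx\Phi\circ\phi'_x$. By \eqref{same} at level $k+1$, any two of the maps $P_x$ are $\approx$ where both are defined.

Let $\{z_b\}$ be a maximal $\theta$-separated subset of $W$. On $\bigcup_x\sigma'_x(B(0,5))$, take a partition of unity $\chi_b$ that is tame in charts and subordinate to the sets $\sigma'_{z_b}(B(0,8))$. Let $P_k$ be the map $\sum\chi_bP_{z_b}$ followed by the nearest point projection onto $Z$. It is tame in charts, and $P_k\approx P_x$. Therefore
\begin{equation}\label{bond}
P_k\circ\sigma_{k+1,x}=\sigma_{k,x}\circ\delta_\theta\circ\tau_{k,x}\qquad\text{on }B(0,9/2),
\end{equation}
where $\tau_{k,x}\approx\tau_x$ together with derivatives. For large $k$ the map $\tau_{k,x}$ is thus tame, and Lemma \ref{differential} applies to it on $B(0,4)$.

By \eqref{bond}, $P_k$ is a local diffeomorphism from $M_{k+1}$ into $M_k$. It is also injective. Indeed, suppose that $\sigma'_x(u)$ and $\sigma'_y(u')$ have the same image, with $u,u'\in B(0,3)$. Then $\phi'_x(u)\approx\phi'_y(u')$ by \eqref{separation}. By \eqref{transition}, both points lie in $\sigma'_x(B(0,4))$, and there $P_k$ is injective.

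\smallskip\noindent{\bf Step 3: the limit.}
Fix a large $k_0$ and put $M=M_{k_0}$. We use the maps $P_k$ to regard every $M_k$, $k>k_0$, as an open subset of $M$, and we restrict the charts to $B(0,3)$. Then (b), (c), and (d) hold.

The maps $\delta_\theta\circ\tau_{k,x}$ are $1/2$-Lipschitz for the Euclidean distance and send $\bar B(0,1)$ into itself. So the images of the charts of level $k$ have diameter $O(2^{-k})$ in $\R^N$, and the nested compact sets $\sigma_{k,x}(\bar B(0,1))$ have exactly one common point $h(x)$. The coordinates $u_k=\sigma_{k,x}^{-1}(h(x))$ are bounded and satisfy $|u_k|\leq\frac12|u_{k+1}|+\eta_k$. Since $\eta_k$ is nonincreasing, $u_k\approx0$ at level $k$.

Now \eqref{transition} shows that $h(W\cap B(x,2r_k))$ lies in the image of $\sigma_{k,x}$. So $h$ is continuous. By \eqref{same},
$$h(y)=\sigma_{k,x}(u)\quad\Longrightarrow\quad y\approx\phi_{k,x}(u)\text{ in }r_k^{-1}X.$$
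This gives the injectivity of $h$ and the two estimates in (a).

Finally, let $B(x,5r_k)\subseteq W$ and $z=\sigma_{k,x}(u)$. Put $x_1=\phi_{k,x}(u)$. By \eqref{transition}, $z=\sigma_{k,x_1}(u')$ with $u'\approx0$. By Lemma \ref{differential}, the set $\delta_\theta\tau_{k,x_1}(B(0,1))$ contains $B(0,\theta/2)$. Hence $z\in\sigma_{k+1,x_1}(B(0,1))$. Repeating this, we find points $x_j\in B(x,4r_k)$ with
$$z\in\sigma_{k+j,x_j}(B(0,1)),\qquad d(x_j,x_{j+1})\leq2r_{k+j}.$$
They converge to a point $x_\infty\in W$, and $h(x_\infty)=\lim h(x_j)=z$. So $h(W)$ contains the image of $\sigma_{k,x}$, and $h$ is open. We identify $W$ with $h(W)$. \qed

\subsection{Proof of Theorem \ref{local}: the sub-Finsler structure}
Let $\zeta_k=\sum_{j\geq k}\eta_j$. Since $\eta_k=O(k^{-p\beta})$, we can choose $p$, depending only on $n$, so that
\begin{equation}\label{summable}
\sum_k\zeta_k^{1/(2s)}<\infty.
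\end{equation}
For $y=\sigma_{k,x}(u)\in W$, define a linear isomorphism $J_{k,x}(y):\g_x\to T_yM\subseteq\R^N$ by
$$J_{k,x}(y)v=\frac1{r_k}\,\frac{d}{dt}\Big|_{t=0}\sigma_{k,x}(u\cdot tv).$$
Write $J_k(y)=J_{k,y}(y)$ and $\Lambda=\theta^{-1}\delta_\theta$. By (b) and (c),
\begin{equation}\label{cocycle}
J_{k,x}(y)=J_k(y)A,\qquad J_{k+1}(y)=J_k(y)\Lambda A_k,
\end{equation}
where $A$ and $A_k$ are $\eta_k$-admissible. The map $\Lambda$ is the identity on $V_1$ and has norm at most $\theta$ on the sum of the other layers.

\proof[Proof of {\rm(1)}]
Split $v=v'+v''$, with $v'$ in the first layer and $v''$ in the others, and set $|v|_*=\norm{v'}+2C_0|v''|$. From \eqref{admissible} we get
$$|\Lambda A_kv'|_*\leq(1+C\eta_k)\norm{v'},\qquad|\Lambda A_kv''|_*\leq(C_0+2C_0^2\theta)|v''|\leq2C_0|v''|.$$
So $\Lambda A_k$ has norm at most $1+C\eta_k$ for $|\cdot|_*$. Consequently all products $\Lambda A_k\cdots\Lambda A_{l-1}$ are uniformly bounded, and so are all the maps $J_{k,x}(y)$.

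Since $d_H(\Lambda A_l\BB_y,\BB_y)\leq\eta_l$, the sets
$$J_k(y)^{-1}J_l(y)\BB_y=\Lambda A_k\cdots\Lambda A_{l-1}\BB_y$$
move by at most $C\eta_l$ when $l$ increases by one. Hence the Hausdorff limit
$$K(y)=\lim_{l\to\infty}J_l(y)\BB_y\subseteq T_yM$$
exists, and for every chart containing $y$ we have
\begin{equation}\label{key}
d_H\big(J_{k,x}(y)^{-1}K(y),\BB_x\big)\leq C\zeta_k.
\end{equation}

The set $K(y)$ is compact, convex, and symmetric. Its dimension is at most $m$, because it is a limit of convex sets of dimension $m$. By \eqref{key} its dimension is at least $m$. Let $\Delta_y$ be its span, and let $\norm{\cdot}$ be the norm with unit ball $K(y)$. Letting $k\to\infty$ in \eqref{key} with $x=y$, and projecting to the first layer, we see that $\Delta_y$ is linearly isometric to the first layer of $G_y$. Finally, \eqref{key} gives
\begin{equation}\label{modulus}
d_H(K(x),K(y))\leq C\zeta_k+C|J_{k,x}(y)-J_{k,x}(x)|.
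\end{equation}
Since $J_{k,x}$ is smooth, $K$ is continuous. \qed

\proof[Proof of {\rm(2)}]
Let $\gamma$ be a curve in $W$, defined on a compact interval. All the terms $o(1)$ below are uniform along $\gamma$.

Suppose that $\gamma$ is Lipschitz in coordinates and that $\dot\gamma\in K(\gamma)$ almost everywhere. Let $x=\gamma(t)$, and consider the curve $c(\rho)=\sigma_{k,x}^{-1}\gamma(t+r_k\rho)$ for $0\leq\rho\leq1$, as long as it is defined. By \eqref{key}, its left-invariant velocity is within $C\zeta_k$ of $\BB_x$. By Gronwall's lemma, $c$ stays within Euclidean distance $C\zeta_k$ of a horizontal curve of speed at most $1$ that starts at $c(0)$. In particular it does not leave the chart. Then (a) gives
$$d\big(\gamma(t),\gamma(t+r_k\rho)\big)\leq r_k(\rho+o(1)).$$
Adding these estimates over consecutive intervals of length $r_k$ and letting $k\to\infty$, we find that $\gamma$ is $1$-Lipschitz for $d$.

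Conversely, let $\gamma$ be $1$-Lipschitz for $d$. Let $x=\gamma(t)$ and $y=\gamma(t+\rho)$, with $r_{k+1}<\rho\leq r_k$. By (a), the points $\sigma_{k,x}^{-1}(x)$ and $\sigma_{k,x}^{-1}(y)$ are joined by a geodesic of $G_x$ of length at most $\rho/r_k+\eta_k$. Apply $\sigma_{k,x}$ to it and rescale time by $r_k$. We get a curve from $x$ to $y$, of duration at most $\rho(1+o(1))$, whose velocity at a point $z$ lies in $J_{k,x}(z)\BB_x$. By \eqref{key} and the continuity of $K$, this velocity is within $o(1)$ of $K(x)$. Since $K(x)$ is convex and contains $0$, the vector $(y-x)/\rho\in\R^N$ is within $o(1)$ of $K(x)$ as well. Thus $\gamma$ is Lipschitz into $\R^N$, and $\dot\gamma\in K(\gamma)$ wherever the derivative exists.

The last assertion of (2) follows because $X$ is geodesic. \qed

\proof[Proof of {\rm(3)}]
By (c) and (d), each $\sigma_{k,x}$ is a tame map composed with tame $1/2$-contractions. So its second derivatives are bounded independently of $k$. Let $r_{l+1}<d(x,y)\leq r_l$ and $k\leq l$. In the chart $\sigma_{k,x}$ the two points are at Euclidean distance at most $C2^{k-l}$. By \eqref{modulus},
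$$d_H(K(x),K(y))\leq C\zeta_k+C\theta^{-k}2^{k-l}.$$
If the rate is polynomial, then $\zeta_k$ decays exponentially. Taking for $k$ a small fixed fraction of $l$, we see that the right-hand side decays exponentially in $l$.

On the other hand, in the chart $\sigma_{l,x}$ the two points are a definite distance apart, by (a). Each map $\delta_\theta\circ\tau_{j,x}$ multiplies Euclidean distances by at least $\theta^s/C_0$. Hence $|x-y|\geq C^{-1}(\theta^s/C_0)^l$, and $K$ is H\"older. \qed

\subsection{Proof of Theorem \ref{local}: the measure and the Poincar\'e inequality}

\proof[Proof of {\rm(4)}]
Let $\nu_{k,x}$ be $r_k^Q$ times the image of Haar measure under $\sigma_{k,x}$. By the Jacobian condition in \eqref{admissible}, the densities of $\nu_{k,x}$, $\nu_{k,y}$, and $\nu_{k+1,y}$ at a point $y$ agree up to a factor $1+O(\eta_k)$. So the densities of $\nu_{k,y}$ at $y$ converge. The limit defines a measure $\mu$ with
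\begin{equation}\label{measure}
\mu=(1+O(\zeta_k))\,\nu_{k,x}\qquad\text{on the part of $W$ covered by }\sigma_{k,x}.
\end{equation}
Its density is therefore positive and continuous, and (a) gives the asymptotics of the measure of balls. \qed

\proof[Proof of {\rm(5)}]
We smooth $f$ one scale at a time, in such a way that the losses in the gradient are summable. All the charts used lie in a small neighborhood of $E$, and all levels are large.

For a smooth function $f$ and a chart $\sigma=\sigma_{k,x}$, put
$$|\nabla f|=\sup_Kdf,\qquad|\nabla^\sigma f|=\sup_{J_{k,x}\BB_x}df,\qquad|D_kf|=|df\circ J_k|.$$
In the chart, $r_k|\nabla^\sigma f|$ is the horizontal gradient $|\nabla_G(f\circ\sigma)|$, and $r_k|D_kf|$ is comparable to the Euclidean gradient. By \eqref{key} and \eqref{cocycle},
$$\big||\nabla f|-|\nabla^\sigma f|\big|\leq C\zeta_k|D_kf|,\qquad|\nabla f|\leq C|D_kf|\leq C'|D_{k+1}f|.$$
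Set $\lambda_k=C_1\zeta_{k-1}$ and $e_k(f)=|\nabla f|+\lambda_k|D_kf|$. If $C_1$ is large enough, then for all charts $\sigma$ of level $k$
\begin{equation}\label{energies}
|\nabla^\sigma f|\leq\min\{e_k(f),e_{k+1}(f)\},\qquad e_k(f)\leq|\nabla^\sigma f|+C\lambda_k|D_kf|.
\end{equation}

Let $\sigma_a$ be the charts of level $k$ centered at the points $x_a$ of a maximal $r_k/100$-separated set. Let $\chi_a$ be a partition of unity, tame in charts, with $\chi_a$ supported in $\sigma_a(B(0,1/20))$. Let $w=\lambda_k^{1/2}$, and let $\varrho_w$ be a standard mollifier supported in $\{|g|\leq w\}$. Define $f_a$ and $S_kf$ by
$$f_a(\sigma_a(u))=\int\varrho_w(g)\,f(\sigma_a(gu))\,dg,\qquad S_kf=\sum_a\chi_af_a.$$
Write $B_a=\sigma_a(B(0,1/10))$, and let $I_a$ be the integral of $|\nabla^{\sigma_a}f|$ over $\sigma_a(B(0,1))$. All integrals on $W$ are taken with respect to $\mu$. In view of \eqref{measure}, we have
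\begin{align*}
\int_{B_a}|f_a-f|&\leq Cr_kw^{1/s}I_a,\\
\int_{B_a}|D_kf_a|&\leq Cw^{-1}I_a,\\
\int\chi_a|\nabla^{\sigma_a}f_a|&\leq\int\chi_a|\nabla^{\sigma_a}f|+C(w+\zeta_k)I_a.
\end{align*}
The first estimate is \eqref{left}. For the second, subtract a constant from $f$, differentiate the mollifier, and use \eqref{PIG} on $B(0,1/5)$. The third holds because left translations preserve both the horizontal gradient and Haar measure, while they change $\chi_a$ by at most $Cw$.

Now $d(S_kf)=\sum\chi_a\,df_a+\sum(f_a-f)\,d\chi_a$, and $e_k(\chi_a)\leq C/r_k$. Let $U$ be a measurable set and $U^+$ its $3r_k$-neighborhood. We add the three estimates over the indices $a$ for which the support of $\chi_a$ meets $U$. By \eqref{energies} and bounded overlap,
\begin{equation}\label{onestep}
\begin{split}
\int_Ue_k(S_kf)&\leq\big(1+C\lambda_k^{1/(2s)}\big)\int_{U^+}e_{k+1}(f),\\
\int_U|S_kf-f|&\leq Cr_k\int_{U^+}e_{k+1}(f).
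\end{split}
\end{equation}
By \eqref{summable}, the product of the factors in the first line converges.

Let now $f$ be $d$-Lipschitz, let $x\in E$, and let $r_{k+1}<2r\leq r_k$. For $l>k$, use the partition of unity of level $l$ to form the smooth function $g_l=\sum f(x_a)\chi_a$. As $l\to\infty$, these functions converge uniformly to $f$. Moreover,
$$e_l(g_l)(y)\leq\frac C{r_l}\sup_{B(y,r_l)}|f-f(y)|.$$
Write $H_l$ for the integral of $e_l(g_l)$ over $B(x,10r_k)$. The integrands are uniformly bounded, so Fatou's lemma gives
$$\limsup_{l\to\infty}H_l\leq C\int_{B(x,10r_k)}\Lip f.$$
Put $g=S_kS_{k+1}\cdots S_{l-1}g_l$. Iterating \eqref{onestep}, we get
$$\int_{B(x,4r_k)}e_k(g)\leq CH_l,\qquad\int_{B(x,4r_k)}|g-g_l|\leq Cr_kH_l.$$
By \eqref{PIG} in the chart $\sigma_{k,x}$ and by \eqref{energies}, there is a constant $c$ with $\int_{B(x,r)}|g-c|\leq Cr_kH_l$. The same bound then holds for $g_l$. Let $l\to\infty$. \qed

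\subsection{Proof of Theorem \ref{main} and of Corollary \ref{pointwise}}
If $X$ is compact, all its tangents have the same type by Lemma \ref{carnot}. So Theorem \ref{main} is Theorem \ref{local} with $W=\Omega=X$.

For the corollary, consider the closed sets
$$E_j=\big\{x\;:\;\dd\big((r^{-1}X,x),(\rho^{-1}X,x)\big)\leq r^{1/j}\text{ whenever }0<\rho<r<1/j\big\}.$$
They cover $X$, so by Baire's theorem the union of their interiors is dense. On $E_j$ the space has tangents with rate $r^{1/j}$. Apply Lemma \ref{carnot} and Theorem \ref{local} to the open balls contained in $E_j$. \qed

\subsection{Proof of Theorem \ref{contact}}
Suppose first that $X$ is a manifold of one of the two kinds. Cover it by finitely many coordinate charts, which in the contact case we take to be Darboux charts with values in the Heisenberg group. In a chart, freeze the norm at a point $x$ and extend it left-invariantly. On $B(x,Rr)$ the two distances have ratio $1+O((Rr)^\alpha)$ for some $\alpha>0$. After rescaling by $1/r$ they differ by $O(R^{1+\alpha}r^\alpha)$. The choice $R=r^{-\alpha/(2+\alpha)}$ gives a polynomial rate.

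Conversely, if the tangents are normed spaces, then $\Delta=TM$ in Theorem \ref{main}. This proves (1).

Assume now that the tangents are Heisenberg groups. By compactness, their horizontal distributions satisfy the contact condition uniformly. We go back to the proof of Proposition \ref{charts}, with $W=X$, and modify the maps $P_k$. By \eqref{transition}, $M_k$ is the union of the finitely many sets $\sigma_{k,x_a}(\bar B(0,2))$, so it is a closed manifold.

Each chart $\sigma_{k,x}$ carries the horizontal distribution of $G_x$ to a hyperplane field on its image. By Lemma \ref{differential}, the orthogonal projections onto two such fields are $\approx$ on overlaps. Average these projections with a tame partition of unity, and take the spectral subspace for the eigenvalues close to $1$. This gives a smooth hyperplane field $\xi_k$ on $M_k$. In every chart it is $\approx$ to the horizontal distribution, together with derivatives. Hence it is a contact structure for large $k$.

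Dilations preserve the horizontal distribution. So, by \eqref{bond}, the field $P_k^*\xi_k$ is also $\approx$ to the horizontal distribution in the charts of level $k+1$, together with derivatives. Locally, let $\alpha_0\approx\alpha_1$ be unit $1$-forms with kernels $\xi_{k+1}$ and $P_k^*\xi_k$. The contact forms $\alpha_t=(1-t)\alpha_0+t\alpha_1$ are well defined up to a common sign. As in the proof of Gray's stability theorem \cite[Theorem 2.2.2]{Geiges}, the conditions
$$\alpha_t(Y_t)=0,\qquad d\alpha_t(Y_t,\cdot)=-\dot\alpha_t\ \text{ on }\ker\alpha_t$$
determine a global vector field $Y_t$. Its time-one map $F_k$ carries $\xi_{k+1}$ to $P_k^*\xi_k$. In charts, $Y_t$ is tame and $\approx0$. So $F_k$ is $\approx$ to the identity, together with derivatives.

Replace $P_k$ by $P_k\circ F_k$. The conclusions of Step 2 remain true, and now $P_k$ maps $\xi_{k+1}$ to $\xi_k$. After the identifications of Step 3, all the $\xi_k$ are restrictions of one smooth contact structure $\xi$ on $M$. Since the maps $J_k(y)$ are uniformly bounded, the set $J_k(y)\BB_y$ lies within $C\eta_k$ of $\xi_y$. Hence $K(y)\subseteq\xi_y$, and $\Delta=\xi$ by dimension. The norm is H\"older by Theorem \ref{local}(3). \qed

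\subsection{Two examples}

\begin{example}[The distribution need not be smooth]\label{ex-rough}
Let $\lambda:\R\to[3,4]$ be $\alpha$-H\"older and nowhere differentiable, and let $\ell$ be a primitive of $\lambda$. On $\R^{10}$, with coordinates $p,q\in\R^4$ and $z\in\R^2$, consider the distribution
$$dz_1=\sum_{i=1}^4p_i\,dq_i,\qquad dz_2=p_2\,dq_2+2p_3\,dq_3+\ell(p_4)\,dq_4,$$
with the Euclidean norm of $(dp,dq)$.

At a point $x$, replace $\ell$ by its first-order Taylor polynomial. The result is a Carnot group. Inside $B(x,\rho)$, the lifts in the two structures of one curve of length $O(\rho)$ in $\R^8$ differ by $O(\rho^{2+\alpha})$ in the variable $z_2$. In both structures, a vertical displacement of size $t$ costs $O(\sqrt t)$. So the two distances differ by $O(\rho^{1+\alpha/2})$, and the space has tangents with a polynomial rate.

The bracket of the tangent defines a pencil of $2$-forms on $\R^8$. Its degenerate members correspond to the four points $0,1,2,\lambda(p_4)$ of a projective line. Their cross-ratio, up to permutations, is an invariant of the tangent. Suppose that an open subset were isometric to a smooth sub-Riemannian manifold. On a smaller, equiregular open set the six values of the cross-ratio would be smooth functions, hence locally Lipschitz along horizontal segments in the direction $p_4$. By Baire's theorem, $\lambda$ would be Lipschitz on some interval, which is false.
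\end{example}

\begin{example}[A rate is needed]\label{ex-slow}
On $\R^2/\Z^2$ let $b(x)=\sin^2(\pi x_1)\sin^2(\pi x_2)$ and
$$w_k(x)=\prod_{j=2}^k\Big(1+\frac{b(2^jx)}j\Big).$$
Let $d_k$ be the length distance of $w_k\norm{dx}_1$, and let $d$ be the increasing limit of the $d_k$. For $\norm{x-y}_1\leq k2^{-k}$ we have $w_k(y)/w_k(x)=1+O(k^{-1}\log k)$. On the lines of the grid of mesh $2^{-k}$ we have $w_l=w_k$ for all $l\geq k$. Moving along successive grids, we see that every point $x$ is within $d$-distance $C2^{-k}w_k(x)$ of a vertex of that grid. So $d$ is continuous, the convergence is uniform, and $d$ is geodesic.

Let $y,z$ be within $k^{1/3}2^{-k}$ of $x$. We bound $d(y,z)$ from below by $d_k(y,z)$, and from above by a path in the dyadic grid of mesh about $2^{-k}/k$. This gives
$$d(y,z)=w_k(x)\Big(\norm{y-z}_1+O\big(2^{-k}k^{-2/3}\log k\big)\Big).$$
Thus every tangent is the plane with the $\ell^1$ norm, and the rate is $O(|\log r|^{-1/3})$.

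By the ergodic theorem, $w_k\to\infty$ almost everywhere. So at almost every point the $d$-ball of radius $r$ has Lebesgue measure $o(r^2)$. Consequently, every nonempty open set has infinite $2$-dimensional Hausdorff measure, and no such set is a continuous Finsler surface.
\end{example}

\end{document}
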